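\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\T}{\mathcal T}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\Q}{\mathcal Q}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\En}{\mathcal E}
\newcommand{\m}{\mathbf m}
\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\mth}{\mu_{\rm Th}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Vis}{Vis}
\DeclareMathOperator{\sys}{sys}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp statistical hyperbolicity in Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

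\begin{abstract}
Dowdall, Duchin and Masur proved that the average distance between two points of a Teichm\"uller ball of radius $r$ is $2r+o(r)$. We determine the distribution of this distance up to constants depending only on the genus $g$. For every center, and every $s$ between a constant and $2r$, the distance is at most $s$ with probability comparable to $e^{-(3g-3)(2r-s)}$. The average is $2r-c+o(1)$, and we identify $c$. We also characterize the measures on directions for which Teichm\"uller space is statistically hyperbolic. The main tool is a Helly theorem: the Teichm\"uller metric itself is coarsely injective.
\end{abstract}

\maketitle

\section{Introduction}

Fix a closed oriented surface $S$ of genus $g\ge2$. Let $\T$ be its Teichm\"uller space, let $d$ be the Teichm\"uller metric, and put $h=6g-6$. The thin parts of $\T$ resemble products \cite{Min}, so $\T$ is not Gromov hyperbolic, but randomly chosen points behave much as they would in negative curvature. Dowdall, Duchin and Masur \cite{DDM} showed that, for several natural measures, the average distance between two points of the ball $\B_r(x)$ is $2r+o(r)$. Following \cite{DLM}, this property is called \emph{statistical hyperbolicity}. It has since been established for harmonic measures of random walks with finite first moment by Azemar, Gadre and Jeffreys \cite{AGJ}, and for counting measure on mapping class group orbits by Han and Yang \cite{HY}.

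These are first-order statements. In real hyperbolic space much more is true: the deficit $2r-d(y,z)$ has bounded mean, it has a limit law, and its tail decays at a rate given by the volume entropy. We show that all of this holds in $\T$.

The unit sphere $\Q^1(x)$ of quadratic differentials on $x$ carries two natural probability measures, the Lebesgue measure $\nu_x$ and the Thurston measure $\tau_x$. Any probability measure $\kappa$ on $\Q^1(x)$ gives a measure on each sphere about $x$, and a visual measure $\Vis(\kappa)$ on $\T$. By a \emph{standard measure} we mean the Masur--Veech measure $\m$, the Hausdorff measure $\eta$, $\Vis(\nu_x)$ or $\Vis(\tau_x)$. Up to scale these include all the measures in the main theorems of \cite{DDM}; see \S\ref{s:compare}. We write $\Prob_r$ and $\Ex_r$ for probability and expectation when $y$ and $z$ are drawn independently from the normalized restriction of such a measure to $\B_r(x)$.

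\begin{main}\label{A}
There is $s_0=s_0(g)$ such that for every $x\in\T$, every standard measure, and all $r,s$ with $s_0\le s\le 2r$,
\[
\Prob_r\bigl(d(y,z)\le s\bigr)\asymp e^{-h(r-s/2)},
\]
with implied constants depending only on $g$. In particular there is $C=C(g)$ with
\[
2r-C\le \Ex_r\,d(y,z)\le 2r\qquad\text{for all $x\in \T$ and $r>0$.}
\]
The same statements hold on spheres, for $\nu_x$ and $\tau_x$.
\end{main}

The center may lie arbitrarily deep in the thin part. The lower bound on the probability holds for \emph{every} probability measure on $\B_r(x)$, so no way of sampling the ball spreads points out better than the standard measures do.

Our second result identifies the constant term. Write $F_q$ for the vertical foliation of $q$. For $q,q'\in\Q^1(x)$ and a probability measure $\kappa$ on $\Q^1(x)$, put
\[
I(q,q')=i(F_q,F_{q'})\in[0,1],\qquad
\En(\kappa)=\iint\log\frac1{I(q,q')}\,d\kappa(q)\,d\kappa(q').
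\]

\begin{main}\label{B}
Fix $x\in\T$ and a standard measure. Let $\kappa=\nu_x$ if the measure is $\Vis(\nu_x)$, and let $\kappa=\tau_x$ otherwise. As $r\to\infty$, the deficit $2r-d(y,z)$ converges in law to
\[
\sigma+\sigma'+\log\frac1{I(q,q')},
\]
where $q,q'$ have law $\kappa$, the variables $\sigma,\sigma'$ are exponential with mean $1/h$, and all four are independent. Moreover $\En(\kappa)$ is bounded in terms of $g$, and
\[
\Ex_r\,d(y,z)=2r-\frac2h-\En(\kappa)+o(1).
\]
On spheres the same holds with $\sigma$, $\sigma'$ and $2/h$ omitted.
\end{main}

We do not obtain a rate for the term $o(1)$.

Both \cite{DDM} and \cite{AGJ} deduce statistical hyperbolicity from a thickness property and a separation property of the measure. For visual measures, these sufficient conditions can be replaced by one that is also necessary.

\begin{main}\label{C}
Let $\kappa$ be any Borel probability measure on $\Q^1(x)$. Let $D_\kappa(r)$ be the average distance with respect to $\kappa$ on the sphere of radius $r$, or with respect to $\Vis(\kappa)$ on the ball of radius $r$.
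\begin{enumerate}
\item $D_\kappa(r)=2r-o(r)$ if and only if $I>0$ holds $\kappa\times\kappa$--almost everywhere.
\item $D_\kappa(r)=2r-O(1)$ if and only if $\En(\kappa)<\infty$.
\end{enumerate}
\end{main}

The harmonic measure of any non-elementary random walk on $\Mod(S)$ is non-atomic and concentrated on minimal uniquely ergodic foliations \cite[Theorem 2.2.4]{KM}. So for closed surfaces, part (1) removes the moment hypothesis from the theorem of \cite{AGJ}.

Theorem~\ref{A} rests on a geometric fact that involves neither measure nor thickness.

\begin{main}\label{D}
There is $C=C(g)$ with the following property. If points $x_j\in\T$ and radii $r_j\ge0$, indexed by any set, satisfy $d(x_j,x_k)\le r_j+r_k$ for all $j,k$, then some $w\in\T$ satisfies $d(x_j,w)\le r_j+C$ for all $j$.
\end{main}

In other words, $(\T,d)$ is \emph{coarsely injective}. Haettel, Hoda and Petyt \cite{HHP} proved that every hierarchically hyperbolic space, and hence $\T$, is quasi-isometric to a coarsely injective space. That does not suffice here, because a multiplicative error in distance would change the exponent in Theorem~\ref{A}. To our knowledge the statement for $d$ itself is new.

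Finally, \cite{DDM} shows that a random triangle is thin along most of its perimeter. It is in fact thin along all of it, with probability close to one.

\begin{main}\label{E}
For the measures $\m$ and $\eta$, every $x\in\T$ and every $\epsilon>0$, there is $\delta>0$ such that
\[
\liminf_{r\to\infty}\Prob_r\bigl(\text{the geodesic triangle $xyz$ is $\delta$--thin}\bigr)\ge1-\epsilon .
\]
\end{main}

Here is an outline of the proofs. We record a point of $\T$ by the set of foliations whose extremal length there is at most one. Haettel \cite{Ha} treats symmetric spaces in a similar way, through convex bodies. Theorem~\ref{D} then follows once we know that foliations with bounded pairwise intersection numbers have bounded length on a single surface. For boundedly many foliations we build that surface from rectangles. The general case follows from Brouwer's fixed point theorem and the quasi-convexity theorem of Lenzhen and Rafi \cite{LR}.

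Now suppose $y,z\in\B_r(x)$ and $d(y,z)\le s$. By Theorem~\ref{D} there is a point $w$ within about $r-s/2$ of $x$ and about $s/2$ of both $y$ and $z$. Counting the choices of $w,y,z$ gives the upper bound in Theorem~\ref{A}. Since $w$ may be thin, we need the volume of a ball of radius $r$ to be $O(e^{hr})$ uniformly in its center, and we prove this in \S\ref{s:volume}.

The limit law combines the sector counts of Athreya, Bufetov, Eskin and Mirzakhani \cite{ABEM} with Miyachi's description \cite{Miy} of the Gromov product at infinity as an intersection number. Theorem~\ref{A} supplies the uniform integrability needed to pass to averages. Related estimates for intersection numbers and Thurston measure appear in Ma's work on boundary representations \cite{Ma}.

\section{Background}

\subsection{Notation}
We write $A\lesssim B$ if $A\le cB$ for a constant $c$ depending only on $g$, and $A\asymp B$ if also $B\lesssim A$. A subscript indicates further dependence. A \emph{curve} is an isotopy class of essential simple closed curves, and balls are closed. The space $\T$ is proper, uniquely geodesic and homeomorphic to $\R^h$. The segment $[x,y]$ depends continuously on its endpoints.

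\subsection{Extremal length}
For $x\in\T$ and a measured foliation $F\in\MF$, put $L_x(F)=\Ext_x(F)^{1/2}$. This function is jointly continuous, and homogeneous of degree one in $F$. The map $q\mapsto F_q$ is a homeomorphism from the space $\Q(x)$ of holomorphic quadratic differentials onto $\MF$, and $L_x(F_q)^2=\|q\|$, the area of $q$ \cite{HM,Ke}. Kerckhoff's formula \cite{Ke} and the sharp form of Minsky's inequality \cite{GM} read
\begin{align}
e^{d(x,y)}&=\max_{F\ne0}L_y(F)/L_x(F),\label{ker}\\
L_x(F)&=\max\{i(F,G):L_x(G)\le1\}.\label{dual}
\end{align}
Together they give
\begin{equation}\label{bil}
e^{d(y,z)}=\max\{i(F,G):L_y(F)\le1,\ L_z(G)\le1\}.
\end{equation}

For $q\in\Q^1(x)$, let $\rho_q(t)$ be the time--$t$ point of the ray in direction $q$. The terminal unit-area differential $q_t$ has vertical foliation $e^tF_q$ and horizontal foliation $e^{-t}F_{-q}$. Hence
\begin{equation}\label{ray}
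L_{\rho_q(t)}(F_q)=e^{-t},\qquad L_{\rho_q(t)}(F_{-q})=e^{t},\qquad i(F_q,F_{-q})=1 .
\end{equation}

A pair $(F,G)$ \emph{fills} if $i(H,F)+i(H,G)>0$ for all nonzero $H\in\MF$. For example, $(F_q,F_{-q})$ fills. Call $F\neq0$ \emph{generic} if $i(F,G)=0$ only when $G$ is a multiple of $F$. Minimal uniquely ergodic foliations are generic, so almost every foliation is generic for the Thurston measure $\mth$ \cite{Mas,Re}. Two non-proportional generic foliations fill.

\begin{lemma}[Filling pairs]\label{fill}
Suppose $(F,G)$ fills and $M>0$. There is a compact subset of $\T$ containing every $w$ such that $L_w(F'),L_w(G')\le M$ for some $(F',G')$ sufficiently close to $(F,G)$.
\end{lemma}

\begin{proof}
Fix $x$. The set $\{L_x=1\}$ is compact, so there is $c$ with $L_x(H)\le c\,(i(H,F')+i(H,G'))$ for all $H$ and all $(F',G')$ near $(F,G)$. By \eqref{dual}, $L_x\le2cML_w$. Now \eqref{ker} bounds $d(x,w)$.
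\end{proof}

\begin{theorem}[Quasi-convexity, Lenzhen--Rafi {\cite[Theorem A]{LR}}]\label{LR}
There is $K_0=K_0(g)\ge1$ such that $L_w(F)\le K_0\max\{L_y(F),L_z(F)\}$ for all $y,z\in\T$, $w\in[y,z]$ and $F\in\MF$.
\end{theorem}

\subsection{Dehn--Thurston coordinates}
For each pants decomposition $P=\{\alpha_1,\dots,\alpha_{3g-3}\}$ we fix Dehn--Thurston coordinates $(m_j,t_j)$ on $\MF$, taken from finitely many models up to $\Mod(S)$; see \cite{PH}. Here $m_j=i(\cdot,\alpha_j)$, and a Dehn twist about $\alpha_j$ replaces $t_j$ by $t_j+m_j$. An integral multicurve has integer coordinates. If it has $m_j=0$, then $|t_j|$ is the weight of $\alpha_j$ in it.

Each $y\in\T$ has a Bers pants decomposition, and its curves satisfy $a_j:=L_y(\alpha_j)\le A_0$ for a constant $A_0=A_0(g)$. Minsky's estimate (\cite[Theorem 5.1 and (4.3)]{Min}; see \cite[Theorem 2.4]{EM} for these coordinates) says that for such a decomposition
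\begin{equation}\label{minsky}
L_y(F)\asymp\sum_j\Bigl(\frac{m_j(F)}{a_j}+a_j\,\bigl|t_j(F)-\theta_j(y)\,m_j(F)\bigr|\Bigr)\qquad(F\in\MF).
\end{equation}
The $\theta_j(y)$ are integers, namely the Fenchel--Nielsen twists of $y$ rounded to a whole number of turns.

We also use the following inequality for the Dehn twist $T_\alpha$. For curves it is contained in \cite[Proposition 3.4]{FM}, and it extends to $\MF$ by continuity and homogeneity:
\begin{equation}\label{twist}
|n|\,i(\alpha,F)\,i(\alpha,G)\le i(F,G)+i(T_\alpha^nF,G).
\end{equation}

\section{A Helly theorem for the Teichm\"uller metric}

We first treat a bounded number of foliations. The square complex dual to a curve system is a classical device; it is used for an analogous problem about hyperbolic length in \cite{AGPS}.

\begin{lemma}[A few foliations]\label{few}
If $F_1,\dots,F_k\in\MF$ have pairwise intersection numbers at most $1$, then some $w\in\T$ satisfies $L_w(F_j)\le\sqrt{2k+2}$ for all $j$.
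\end{lemma}

\begin{proof}
We may assume that no $F_j$ is zero. Fix a filling pair of curves $\gamma_{k+1},\gamma_{k+2}$. Give them weights $b_{k+1},b_{k+2}>0$ so small that the weighted curves have intersection number at most $1$ with each other and with each $F_j$. Approximate each $F_j$ by a weighted curve $b_j\gamma_j$, so that all $k+2$ curves are distinct and $b_jb_l\,i(\gamma_j,\gamma_l)\le2$ for all $j,l$.

Put the curves in minimal position with no triple points. Their complement is a union of disks, so there is a dual cell decomposition of $S$ with one quadrilateral for each crossing. Make the quadrilateral at a crossing of $\gamma_j$ and $\gamma_l$ a Euclidean rectangle, in which the sides crossed by $\gamma_j$ have length $b_j$ and the other two have length $b_l$. These rectangles glue to a Euclidean cone metric, which defines a point $w\in\T$.

Since $\gamma_j$ is simple, the rectangles along it form an embedded open annulus of height $b_j$ and circumference $\sum_l b_l\,i(\gamma_j,\gamma_l)$. Extremal length is at most the reciprocal of the modulus of this annulus, so
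\[
\Ext_w(b_j\gamma_j)\le\sum_l b_jb_l\,i(\gamma_j,\gamma_l)\le2(k+1)\qquad(1\le j\le k+2).
\]
By Lemma~\ref{fill}, applied to the last two curves, $w$ lies in a compact set independent of the approximation. Let $b_j\gamma_j\to F_j$ and pass to a subsequential limit of the points $w$.
\end{proof}

We now remove the dependence on $k$, by an argument in the tradition of the Knaster--Kuratowski--Mazurkiewicz lemma and topological Helly theorems.

\begin{theorem}[Helly theorem for foliations]\label{helly}
There is $K=K(g)$ with the following property. Suppose $\F\subset\MF$ is finite or contains a filling pair, and $i(F,G)\le1$ for all $F,G\in\F$. Then some $w\in\T$ satisfies $L_w(F)\le K$ for all $F\in\F$.
\end{theorem}

\begin{proof}
Put $A=\sqrt{2h+4}$ and $K=K_0^hA$. The sets $\{w:L_w(F)\le K\}$ are closed, and for a filling pair the intersection of the two sets is compact. So it suffices to treat finite $\F$.

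Suppose the conclusion fails. Then the open sets $U_F=\{w:L_w(F)>K\}$ cover $\T$. Since $\T$ has covering dimension $h$, there is a partition of unity $(\varphi_F)_{F\in\F}$ such that $\varphi_F$ vanishes outside $U_F$ and at most $h+1$ of the functions are nonzero at any point. It defines a continuous map $\varphi\colon\T\to\Sigma$, where $\Sigma$ is the $h$--skeleton of the simplex with vertex set $\F$.

Each simplex $\Delta$ of $\Sigma$ has at most $h+1$ vertices. By Lemma~\ref{few} there is a point $w_\Delta$ with $L_{w_\Delta}(F)\le A$ for every vertex $F$ of $\Delta$. Define a continuous map $\psi\colon\Sigma\to\T$ by induction on skeleta. Send the barycenter of $\Delta$ to $w_\Delta$, and send the segment from the barycenter to a point $p'\in\partial\Delta$ at constant speed onto $[w_\Delta,\psi(p')]$.

We claim that if $p$ lies in a $k$--simplex $\Delta$, and its barycentric coordinate $p_F$ is maximal, then
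\[
L_{\psi(p)}(F)\le K_0^kA .
\]
Note that $F$ is a vertex of $\Delta$. If $p$ is the barycenter, the claim holds by the choice of $w_\Delta$. Otherwise $p$ lies on a segment from the barycenter to some $p'\in\partial\Delta$, and the coordinate $p'_F$ is also maximal. By induction $L_{\psi(p')}(F)\le K_0^{k-1}A$. As $L_{w_\Delta}(F)\le A$, Theorem~\ref{LR} proves the claim.

The map $\psi\circ\varphi$ is a continuous self-map of $\T\cong\R^h$ whose image lies in a compact set. By Brouwer's theorem it has a fixed point $w$. Choose $F$ with $\varphi_F(w)$ maximal. Then $w\in U_F$, so $L_w(F)>K$. But the claim gives $L_w(F)=L_{\psi(\varphi(w))}(F)\le K$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Let $\F=\bigcup_j\{F:L_{x_j}(F)\le e^{-r_j}\}$. This set contains a filling pair. If $F$ is in the $j$th set and $G$ in the $k$th, then \eqref{bil} gives $i(F,G)\le e^{d(x_j,x_k)-r_j-r_k}\le1$. The point $w$ given by Theorem~\ref{helly} satisfies $L_w\le Ke^{r_j}L_{x_j}$ for each $j$. By \eqref{ker}, $d(x_j,w)\le r_j+\log K$.
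\end{proof}

\section{Measures and volume growth}

\subsection{Comparing measures}\label{s:compare}
The measure $\m$ is the projection to $\T$ of the Masur--Veech measure on unit-area quadratic differentials. It is $\Mod(S)$--invariant and gives moduli space finite volume. By \cite[\S4]{DDM}, the symplectic and Holmes--Thompson measures are multiples of $\m$, and the Busemann measure is the $h$--dimensional Hausdorff measure $\eta$. Moreover $\eta=f\m$ for a $\Mod(S)$--invariant function $f\asymp1$. By \cite[Lemma 3.1]{EM}, there is $R_0=R_0(g)$ such that
\begin{equation}\label{local}
\m(\B_R(x))\asymp_R1\qquad\text{for all $x\in\T$ and $R\ge R_0$.}
\end{equation}

By a theorem of Mirzakhani \cite[Theorem 5.10]{Du}, the number $\Lambda=\mth\{L_x\le1\}$ does not depend on $x$. Thus
\begin{equation}\label{Lambda}
\mth\{F:L_x(F)\le a\}=\Lambda a^h\qquad(x\in\T,\ a>0).
\end{equation}
For $U\subset\Q^1(x)$, consider the cone $\{aq:q\in U,\ 0\le a\le1\}$. We let $\nu_x(U)$ be its Lebesgue measure, normalized so that the unit ball of $\Q(x)$ has mass one. We let $\tau_x(U)$ be $\Lambda^{-1}$ times the Thurston measure of its image in $\MF$. The measure $s_x$ of \cite{DDM} is a multiple of $\nu_x$, because Masur--Veech measure is a multiple of the symplectic volume, which is Lebesgue measure on each fiber. In the polar coordinates $(q,t)\mapsto\rho_q(t)$, the visual measure $\Vis(\kappa)$ is $e^{ht}\,d\kappa(q)\,dt$.

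\begin{lemma}[Domination]\label{dom}
For every $x\in \T$ we have $\nu_x\lesssim\tau_x$.
\end{lemma}

\begin{proof}
The differentials with simple zeros have full Lebesgue measure in $\Q(x)$. On this set, by Dumas \cite[Theorems 5.3 and 5.8]{Du}, the pullback of $\mth$ is a fixed multiple of the volume form of the K\"ahler metric
\[
|\phi|_q^2=\int_x\frac{|\phi|^2}{4|q|},\qquad\phi\in T_q\Q(x)=\Q(x).
\]
(The metric is invariant under $q\mapsto-q$, so it does not matter whether horizontal or vertical foliations are used.) If $\|q\|\le1$, Cauchy--Schwarz gives $\|\phi\|\le2|\phi|_q$. The unit ball of $|\cdot|_q$ therefore has normalized Lebesgue measure at most $2^h$. Hence the K\"ahler volume has density $\gtrsim1$ at $q$.
\end{proof}

\subsection{Uniform volume growth}\label{s:volume}
For a fixed center, $\m(\B_r(x))$ is asymptotic to a multiple of $e^{hr}$ \cite{ABEM}. Uniformly in the center, Eskin and Mirzakhani \cite[Proposition 4.5]{EM} obtain a bound of order $e^{(h+\epsilon)r}$ for each $\epsilon>0$. We remove the $\epsilon$. The idea of comparing points of $\T$ with integral multicurves comes from \cite[\S5]{ABEM}.

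\begin{theorem}[Uniform growth]\label{growth}
There are $D,r_0>0$, depending only on $g$, such that the following hold for every $x\in\T$.
\begin{enumerate}
\item For $r\ge0$, the ball $\B_r(x)$ is covered by $\lesssim e^{hr}$ sets of diameter at most $D$. Consequently $\m(\B_r(x))\lesssim e^{hr}$.
\item For $r\ge r_0$ we have $\m(\B_r(x))\gtrsim e^{hr}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $R=e^r$. Assign to each $y\in\B_r(x)$ a Bers decomposition $P=\{\alpha_j\}$, and write $a_j=L_y(\alpha_j)$ and $b_j=L_x(\alpha_j)$. Let $s_j$ be the power of $2$ with $s_j/2<a_j\le s_j$. By \eqref{ker},
\begin{equation}\label{range}
b_j\le Rs_j,\qquad b_j\le A_0R,\qquad s_j\le2\min\{A_0,Rb_j\}.
\end{equation}

\emph{Step 1: fixed $P$ and $(s_j)$.} Let $y,y'\in\B_r(x)$ have the same $P$ and $(s_j)$. Fix $j$, and put $\theta=\theta_j(y)$ and $\theta'=\theta_j(y')$. Let $H_n$ be the foliation with $(m_j,t_j)=(1,n)$ and all other coordinates zero. By \eqref{minsky}, both $L_y(H_\theta)$ and $L_{y'}(H_{\theta'})$ are $\lesssim1/s_j$. Hence $L_x(H_\theta)$ and $L_x(H_{\theta'})$ are $\lesssim R/s_j$.

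These two foliations differ by $|\theta-\theta'|$ Dehn twists about $\alpha_j$. Apply \eqref{twist} with $G$ chosen by \eqref{dual} so that $L_x(G)=1$ and $i(\alpha_j,G)=b_j$. We get
\[
|\theta-\theta'|\,b_j\le L_x(H_\theta)+L_x(H_{\theta'})\lesssim R/s_j .
\]
So the values of $\theta_j$ lie in an interval of length $\lesssim R/(s_jb_j)$. By \eqref{range}, this interval is covered by $\lesssim1+Rs_j/b_j\le2Rs_j/b_j$ intervals of length $s_j^{-2}$.

If $|\theta_j(y)-\theta_j(y')|\le s_j^{-2}$ for all $j$, then \eqref{minsky} gives $L_y\asymp L_{y'}$, and so $d(y,y')$ is at most a constant $D=D(g)$. The points with given $P$ and $(s_j)$ are therefore covered by $\lesssim\prod_jRs_j/b_j$ sets of diameter at most $D$.

\emph{Step 2: summing over $(s_j)$.} Each $s_j$ ranges over powers of $2$ subject to the upper bound in \eqref{range}. Summing the geometric series, the points with given $P$ are covered by $\lesssim\prod_jW_j$ sets of diameter at most $D$, where
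\[
W_j=\bigl\lceil\min\{R/b_j,\ R^2\}\bigr\rceil .
\]

\emph{Step 3: summing over $P$.} The product $\prod_jW_j$ is the number of multicurves $\gamma=\sum_jk_j\alpha_j$ with integer weights $1\le k_j\le W_j$. Different decompositions $P$ give different multicurves. Each such $\gamma$ has weights at most $R^2+1$. By \eqref{dual} and \eqref{range}, it also satisfies
\[
L_x(\gamma)\le\sum_jk_jb_j\le\sum_j(R+b_j)\lesssim R .
\]

We count multicurves with these two properties in the coordinates $(m_l,t_l)$ of a Bers decomposition $\{\omega_l\}$ of $x$. Put $c_l=L_x(\omega_l)\le A_0$. By \eqref{minsky},
\[
m_l\lesssim Rc_l,\qquad|t_l-\theta_l(x)m_l|\lesssim R/c_l .
\]
The number of possible pairs $(m_l,t_l)$ with $m_l\ge1$ is thus $\lesssim Rc_l(1+R/c_l)\lesssim R^2$. If $m_l=0$, then $|t_l|$ is the weight of $\omega_l$ in $\gamma$, which again leaves $\lesssim R^2$ possibilities. In all there are $\lesssim R^{2(3g-3)}=e^{hr}$ multicurves. This proves the covering statement, and the volume bound in (1) follows from \eqref{local}.

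For (2), let $r\ge r_0:=R_0$ and put $u=r-R_0$. Choose a maximal set of points $w_1,\dots,w_N\in\B_u(x)$ at mutual distances greater than $2R_0$. For each $q\in\Q^1(x)$, some $w_k$ is within $2R_0$ of $\rho_q(u)$, and then $L_{w_k}(F_q)\le e^{2R_0-u}$. So the sets $\{L_{w_k}\le e^{2R_0-u}\}$ cover $\{L_x\le1\}$, and \eqref{Lambda} gives $N\gtrsim e^{hr}$. The balls $\B_{R_0}(w_k)$ are disjoint and lie in $\B_r(x)$. Now apply \eqref{local}.
\end{proof}

\subsection{Directions of random points}
Write a point of $\B_r(x)\setminus\{x\}$ as $y=\rho_q(r-\sigma)$, with $q\in\Q^1(x)$ and $\sigma\ge0$.

\begin{lemma}[Polar coordinates]\label{polar}
Fix $x$ and a standard measure $\mu$, and let $\kappa$ be as in Theorem~\ref{B}. As $r\to\infty$, the law of $(q,\sigma)$ converges weakly to $\kappa\times he^{-h\sigma}d\sigma$. If $\mu$ is $\m$ or $\eta$, then the law of the image of $y$ in moduli space converges, in total variation, to the normalized measure induced by $\mu$.
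\end{lemma}

\begin{proof}
For visual measures the assertion is immediate from the definition. So let $\mu=f\m$, with $f\asymp1$ invariant under $\Mod(S)$, and let $\Omega$ be a fundamental domain for $\Mod(S)$. For an open set $U\subset\Q^1(x)$ with $\tau_x$--null boundary, let $N_r(w,U)$ be the number of points of $\Mod(S)\cdot w$ in $\B_r(x)$ whose direction from $x$ lies in $U$. We use \cite[Theorems 1.2, 1.3 and 2.9]{ABEM}. Since $\Lambda$ is constant, they provide $c=c(g)>0$ such that
\[
e^{-hr}N_r(w,U)\to c\,\tau_x(U)\ \text{ for almost every $w$},\qquad e^{-hr}\m(\B_r(x))\to c\,\m(\Omega).
\]
Now $\m(\B_r(x))=\int_\Omega N_r(w,\Q^1(x))\,d\m(w)$. By Scheff\'e's lemma, $e^{-hr}N_r(\cdot,\Q^1(x))\to c$ in $L^1(\Omega)$, which gives the second assertion.

The smaller functions $e^{-hr}N_r(\cdot,U)$ then also converge in $L^1(\Omega)$. Integrating against $f$, we find that the part of $\B_r(x)$ with direction in $U$ has $\mu$--measure $(c\,\tau_x(U)\mu(\Omega)+o(1))e^{hr}$. Apply this with $r-a$ in place of $r$ to get $\Prob_r(q\in U,\ \sigma\ge a)\to\tau_x(U)e^{-ha}$ for each $a\ge0$.
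\end{proof}

\section{Separation of pairs of rays}

\subsection{Intersection number and distance}
The next lemma, and the first assertion of the one after it, are essentially contained in Miyachi's work \cite{Miy}. We include the short proofs.

\begin{lemma}[Lower bound]\label{lower}
For $q,q'\in\Q^1(x)$ and $s,t\ge0$,
\[
d(\rho_q(s),\rho_{q'}(t))\ge s+t+\log I(q,q').
\]
\end{lemma}

\begin{proof}
By \eqref{ray}, we may take $F=e^sF_q$ and $G=e^tF_{q'}$ in \eqref{bil}.
\end{proof}

\begin{lemma}[Generic limits]\label{limit}
Suppose $q_n\to q$ and $q_n'\to q'$ in $\Q^1(x)$, where $q\ne q'$ and both $F_q$ and $F_{q'}$ are generic. Let $s_n,t_n\to\infty$, and put $y_n=\rho_{q_n}(s_n)$ and $z_n=\rho_{q_n'}(t_n)$. Then
\[
d(y_n,z_n)-s_n-t_n\to\log I(q,q'),
\]
and the distance from $x$ to $[y_n,z_n]$ stays bounded.
\end{lemma}

\begin{proof}
Since $I(q,q')>0$, Lemma~\ref{lower} gives $d(y_n,z_n)>s_n$ for large $n$. By \eqref{ray}, the two foliations of the geodesic $[y_n,z_n]$ can be scaled to foliations $A_n,B_n$ such that, for $w\in[y_n,z_n]$,
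\[
L_w(A_n)=e^{d(y_n,w)-s_n},\quad L_w(B_n)=e^{d(z_n,w)-t_n},\quad i(A_n,B_n)=e^{d(y_n,z_n)-s_n-t_n}.
\]
Then $L_x(A_n)\le1$ by \eqref{ker}, and $i(A_n,F_{q_n})\le e^{-2s_n}$ by \eqref{dual} at $y_n$. The same holds for $B_n$ with $q'_n$ and $t_n$. By genericity, every subsequential limit of $(A_n,B_n)$ has the form $(aF_q,bF_{q'})$ with $a,b\le1$. Lemma~\ref{lower} says that $i(A_n,B_n)\ge I(q_n,q_n')$, which forces $a=b=1$. Thus $(A_n,B_n)\to(F_q,F_{q'})$, and the first assertion follows.

At the point $w_n\in[y_n,z_n]$ at distance $s_n$ from $y_n$, both $A_n$ and $B_n$ have length at most $1$. Lemma~\ref{fill} shows that $w_n$ stays in a compact set.
\end{proof}

\subsection{An upper bound for all pairs of rays}
Theorem~\ref{C} requires a converse to Lemma~\ref{lower} with no genericity assumption. Let $\ell_q$ denote flat length, and let $\sys(q)$ be the flat length of the shortest homotopically nontrivial loop. Finer comparisons of flat and extremal length are given in \cite{LR}. The following crude one has a direct length--area proof.

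\begin{lemma}[Flat and extremal length]\label{flat}
For $q\in\Q^1(y)$ and any curve $\gamma$, we have $L_y(\gamma)\lesssim\ell_q(\gamma)/\sys(q)$.
\end{lemma}

\begin{proof}
Let $\delta=\sys(q)$. Choose the Jenkins--Strebel differential $\phi\in\Q^1(y)$ with core $\gamma$, so that $L_y(\gamma)=\ell_\phi(\gamma)$. Both flat metrics lift to CAT(0) metrics on the universal cover.

Fix a point $p$ of the cover. The open $q$--ball of radius $\delta/2$ about $p$ embeds in $S$. For $u<\delta/2$, the $q$--circle $C_u$ of radius $u$ is a Jordan curve. Its $q$--length is at most $(4g-2)\pi u$, because the total excess cone angle on $S$ is $(4g-4)\pi$. By Cauchy--Schwarz,
\[
\int_{\delta/4}^{\delta/2}\frac{\operatorname{length}_\phi(C_u)^2}{u}\,du
\le(4g-2)\pi\int_{\delta/4}^{\delta/2}\!\int_{C_u}\Bigl|\frac\phi q\Bigr|\,ds_q\,du\le(4g-2)\pi .
\]
So some $C_u$ with $u\ge\delta/4$ lies in a $\phi$--ball of radius $\lesssim1$. This ball is simply connected, so it contains the disk bounded by $C_u$. Hence points at $q$--distance at most $\delta/4$ are at $\phi$--distance $\lesssim1$. Subdividing a lift of the $q$--geodesic of $\gamma$ gives $\ell_\phi(\gamma)\lesssim\lceil4\ell_q(\gamma)/\delta\rceil\lesssim\ell_q(\gamma)/\delta$.
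\end{proof}

\begin{proposition}[Two-sided estimate]\label{two}
For each $x$ there is $C_x$ such that for all $q,q'\in\Q^1(x)$ and $t\ge0$, writing $I=I(q,q')$,
\[
\tfrac14\min\Bigl\{2t,\ \log\frac1I\Bigr\}-C_x\ \le\ 2t-d(\rho_q(t),\rho_{q'}(t))\ \le\ \log\frac1I .
\]
\end{proposition}

\begin{proof}
The right-hand inequality is Lemma~\ref{lower}. For the other, compactness of $\Q^1(x)$ gives $\sys(q_s)\ge e^{-s}\sys(q)\gtrsim_xe^{-s}$. For a curve $\gamma$ we also have
\[
\ell_{q_s}(\gamma)\le e^si(\gamma,F_q)+e^{-s}i(\gamma,F_{-q})\le e^si(\gamma,F_q)+e^{-s}L_x(\gamma).
\]
Lemma~\ref{flat} and the density of weighted curves now give
\begin{equation}\label{along}
L_{\rho_q(s)}(G)\lesssim_xe^{2s}\,i(G,F_q)+L_x(G)\qquad(q\in\Q^1(x),\ G\in\MF,\ s\ge0).
\end{equation}

Put $u=\frac12\min\{2t,\log(1/I)\}$ and $z=\rho_{q'}(u)$. Since $e^{2u}I\le1$, applying \eqref{along} to the ray of $q'$ gives $L_z(F_q)\lesssim_x1$. So any $G$ with $L_z(G)=1$ satisfies $i(G,F_q)\lesssim_x1$ and $L_x(G)\le e^u$. Applying \eqref{along} with $s=u/2$ yields $L_{\rho_q(u/2)}(G)\lesssim_xe^u$. By \eqref{ker}, $d(\rho_q(u/2),z)\le u+C_x$. Therefore
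\[
d(\rho_q(t),\rho_{q'}(t))\le(t-u/2)+(u+C_x)+(t-u)=2t-u/2+C_x.\qedhere
\]
\end{proof}

We do not claim that the coefficient $\frac14$ is optimal.

\subsection{The probability of a small intersection number}

\begin{proposition}[Small intersections]\label{small}
For every $x\in\T$, for $\kappa=\tau_x$ or $\nu_x$, and for every $\epsilon>0$,
\[
(\kappa\times\kappa)\{I\le\epsilon\}\lesssim\epsilon^{h/2}.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{dom} we may take $\kappa=\tau_x$, and we may assume $\epsilon=e^{-2t}$ with $t\ge0$. It suffices to bound the $\mth\times\mth$--measure of
\[
Z=\{(F,G):L_x(F)\le1,\ L_x(G)\le1,\ i(F,G)\le e^{-2t}\}.
\]
For $(F,G)\in Z$, the family $\{e^tF,e^tG\}\cup\{H:L_x(H)\le e^{-t}\}$ has pairwise intersection numbers at most $1$, by \eqref{dual}. Theorem~\ref{helly} and \eqref{ker} give a point $w$ with
\[
d(x,w)\le t+\log K,\qquad L_w(F),\,L_w(G)\le Ke^{-t}.
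\]
By Theorem~\ref{growth}, every such $w$ is within $D$ of one of $\lesssim e^{ht}$ fixed points $w_k$. So $Z$ is covered by the sets $\{L_{w_k}\le Ke^{D-t}\}^2$. By \eqref{Lambda}, its measure is $\lesssim e^{ht}e^{-2ht}=\epsilon^{h/2}$.
\end{proof}

\section{Statistical hyperbolicity}

We now prove Theorems~\ref{A}, \ref{B} and \ref{C}.

\begin{proof}[Proof of Theorem~\ref{A}]
Put $s_0=\max\{D,2r_0\}$.

\emph{Lower bound.} Let $D\le s\le2r$ and put $u=r-(s-D)/2$, so that $0\le u\le r$. Cover $\B_u(x)$ by $N\lesssim e^{hu}$ sets of diameter at most $D$. The closed $(r-u)$--neighborhoods of these sets cover $\B_r(x)$ and have diameter at most $s$. So $\B_r(x)$ can be partitioned into $N$ Borel sets of diameter at most $s$. For any probability measure on the ball, Cauchy--Schwarz shows that two independent points fall in the same set with probability at least $1/N\gtrsim e^{-h(r-s/2)}$. This applies in particular to measures on the sphere.

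We prove the upper bound in the larger range $r\ge r_0$, $0\le s\le2r$.

\emph{Upper bound for $\m$ and $\eta$.} It suffices to treat $\m$. Suppose $y,z\in\B_r(x)$ and $d(y,z)\le s$. The points $x,y,z$, with radii $r-s/2$, $s/2$, $s/2$, satisfy the hypothesis of Theorem~\ref{D}. So there is $w\in\B_{r-s/2+C}(x)$ with $y,z\in\B_{s/2+C}(w)$. By Theorem~\ref{growth}, every such $w$ is within $D$ of one of $\lesssim e^{h(r-s/2)}$ fixed points $w_k$. The set of pairs $(y,z)$ in question therefore has $\m\times\m$--measure at most
\[
\sum_k\m\bigl(\B_{s/2+C+D}(w_k)\bigr)^2\lesssim e^{h(r-s/2)}e^{hs}.
\]
Divide by $\m(\B_r(x))^2\gtrsim e^{2hr}$.

\emph{Upper bound for visual measures.} Write $y=\rho_q(r-\sigma)$ and $z=\rho_{q'}(r-\sigma')$. The variables $q,q',\sigma,\sigma'$ are independent, and $\sigma,\sigma'$ have density $\lesssim e^{-h\sigma}$. By Lemma~\ref{lower}, $d(y,z)\le s$ implies $I(q,q')\le e^{s-2r+\sigma+\sigma'}$. Proposition~\ref{small} gives
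\[
\Prob_r(d(y,z)\le s)\lesssim e^{-h(r-s/2)}\bigl(\Ex_r\,e^{h\sigma/2}\bigr)^2\lesssim e^{-h(r-s/2)}.
\]
For spheres, take $\sigma=\sigma'=0$.

Finally, for $r\ge r_0$,
\[
\Ex_r\bigl(2r-d(y,z)\bigr)=\int_0^{2r}\Prob_r\bigl(d(y,z)\le2r-v\bigr)\,dv\lesssim\int_0^\infty e^{-hv/2}\,dv\lesssim1 .
\]
For $r<r_0$ the deficit is at most $2r_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $r_n\to\infty$. By Lemma~\ref{polar} and Skorokhod's theorem, we may realize the polar coordinates $(q_n,\sigma_n,q_n',\sigma_n')$ of random pairs $(y_n,z_n)$ in $\B_{r_n}(x)$ on one probability space so that they converge almost surely. The limit $(q,\sigma,q',\sigma')$ has the law in the statement.

By Lemma~\ref{dom}, $\kappa$ is absolutely continuous with respect to $\tau_x$. So almost surely $q\neq q'$, and $F_q$ and $F_{q'}$ are generic. Lemma~\ref{limit} gives
\[
2r_n-d(y_n,z_n)\to\sigma+\sigma'+\log\frac1{I(q,q')}\quad\text{almost surely.}
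\]
This proves convergence in law. By the upper bound in Theorem~\ref{A}, the deficits have uniformly exponential tails. They are therefore uniformly integrable, and their means converge to $2/h+\En(\kappa)$. Proposition~\ref{small} gives $\En(\kappa)\lesssim1$. For spheres, take $\sigma_n=\sigma_n'=0$ throughout.
\end{proof}

\begin{remark}[Orbits]
Theorems~\ref{A} and \ref{B} also hold for counting measure on an orbit $\Mod(S)\cdot x'$, with $\kappa=\tau_x$, for large $r$ and with constants depending on $x$ and $x'$. Indeed, a set of diameter $D$ contains boundedly many orbit points, and the orbit counts of \cite{ABEM} replace Theorem~\ref{growth}(2) and Lemma~\ref{polar}. This sharpens the result of \cite{HY} for $\T$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{C}]
Moving two points of the ball radially out to the sphere changes their distance by at most $\sigma+\sigma'$, whose mean is at most $2/h$. So it suffices to treat spheres. There $2r-D_\kappa(r)$ is the $\kappa\times\kappa$--integral of
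\[
\Delta_r(q,q')=2r-d(\rho_q(r),\rho_{q'}(r))\in[0,2r].
\]
By Proposition~\ref{two}, $\Delta_r/r\to0$ where $I>0$, while $\Delta_r\ge r/2-C_x$ where $I=0$. Bounded convergence gives (1). The same proposition gives
\[
\tfrac14\iint\min\Bigl\{2r,\log\frac1I\Bigr\}\,d\kappa\,d\kappa-C_x\ \le\ 2r-D_\kappa(r)\ \le\ \En(\kappa),
\]
and (2) follows by monotone convergence.
\end{proof}

\section{Thin triangles}

Let $\T_a$ be the set of surfaces with no curve of hyperbolic length less than $a$. As in \cite{DDM}, we use Rafi's fellow traveling theorem \cite[Theorem C]{Ra}, in the following form. Given $a,R>0$, there is $\delta$ such that if $x,y\in\T_a$ and $d(x,w)\le R$, then $[x,y]$ and $[w,y]$ are at Hausdorff distance at most $\delta$.

\begin{proof}[Proof of Theorem~\ref{E}]
By the second assertion of Lemma~\ref{polar}, there is $a>0$ such that $x\in\T_a$ and $\Prob_r(y,z\in\T_a)\ge1-\epsilon/2$ for all large $r$.

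We claim that there is $R$ with $\Prob_r(d(x,[y,z])\le R)\ge1-\epsilon/2$ for all large $r$. Otherwise there are $r_n\to\infty$ with $\Prob_{r_n}(d(x,[y,z])>n)>\epsilon/2$. In the coupling from the proof of Theorem~\ref{B}, Lemma~\ref{limit} shows that $\sup_nd(x,[y_n,z_n])$ is almost surely finite. This is a contradiction.

So for large $r$, with probability at least $1-\epsilon$, the points $x,y,z$ lie in $\T_a$ and some $w\in[y,z]$ is within $R$ of $x$. Then $[x,y]$ is within Hausdorff distance $\delta$ of $[w,y]$, and $[x,z]$ is within Hausdorff distance $\delta$ of $[w,z]$. Since $[y,z]=[y,w]\cup[w,z]$, each side of the triangle lies within $\delta$ of the union of the other two.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGPS} T. Aougab, J. Gaster, P. Patel and J. Sapir, \emph{Building hyperbolic metrics suited to closed curves and applications to lifting simply}, Math. Res. Lett. 24 (2017).

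\bibitem{ABEM} J. Athreya, A. Bufetov, A. Eskin and M. Mirzakhani, \emph{Lattice point asymptotics and volume growth on Teichm\"uller space}, Duke Math. J. 161 (2012).

\bibitem{AGJ} A. Azemar, V. Gadre and L. Jeffreys, \emph{Statistical hyperbolicity for harmonic measure}, Int. Math. Res. Not. (2022); arXiv:1909.13811.

\bibitem{DDM} S. Dowdall, M. Duchin and H. Masur, \emph{Statistical hyperbolicity in Teichm\"uller space}, Geom. Funct. Anal. 24 (2014).

\bibitem{DLM} M. Duchin, S. Leli\`evre and C. Mooney, \emph{Statistical hyperbolicity in groups}, Algebr. Geom. Topol. 12 (2012).

\bibitem{Du} D. Dumas, \emph{Skinning maps are finite-to-one}, Acta Math. 215 (2015).

\bibitem{EM} A. Eskin and M. Mirzakhani, \emph{Counting closed geodesics in moduli space}, J. Mod. Dyn. 5 (2011).

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

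\bibitem{GM} F. Gardiner and H. Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991).

\bibitem{Ha} T. Haettel, \emph{Injective metrics on buildings and symmetric spaces}, Bull. Lond. Math. Soc. 54 (2022).

\bibitem{HHP} T. Haettel, N. Hoda and H. Petyt, \emph{Coarse injectivity, hierarchical hyperbolicity and semihyperbolicity}, Geom. Topol. 27 (2023).

\bibitem{HY} S. Han and W. Yang, \emph{Generic free subgroups and statistical hyperbolicity}, arXiv:1812.06265.

\bibitem{HM} J. Hubbard and H. Masur, \emph{Quadratic differentials and foliations}, Acta Math. 142 (1979).

\bibitem{KM} V. Kaimanovich and H. Masur, \emph{The Poisson boundary of the mapping class group}, Invent. Math. 125 (1996).

\bibitem{Ke} S. Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller space}, Topology 19 (1980).

\bibitem{LR} A. Lenzhen and K. Rafi, \emph{Length of a curve is quasi-convex along a Teichm\"uller geodesic}, J. Differential Geom. 88 (2011).

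\bibitem{Ma} B. Ma, \emph{Boundary representations of mapping class groups}, arXiv:2208.10223.

\bibitem{Mas} H. Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. 115 (1982).

\bibitem{Min} Y. Minsky, \emph{Extremal length estimates and product regions in Teichm\"uller space}, Duke Math. J. 83 (1996).

\bibitem{Miy} H. Miyachi, \emph{Unification of extremal length geometry on Teichm\"uller space via intersection number}, Math. Z. 278 (2014).

\bibitem{PH} R. Penner and J. Harer, \emph{Combinatorics of train tracks}, Princeton Univ. Press, 1992.

\bibitem{Ra} K. Rafi, \emph{Hyperbolicity in Teichm\"uller space}, Geom. Topol. 18 (2014).

\bibitem{Re} M. Rees, \emph{An alternative approach to the ergodic theory of measured foliations on surfaces}, Ergodic Theory Dynam. Systems 1 (1981).

\end{thebibliography}

\end{document}
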